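\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amstext}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pth}{\operatorname{path}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{The $(p,q)$ property in families of axis-parallel boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix integers $d\ge 3$ and $q\ge 2$, and consider families of axis-parallel boxes in $\R^d$ in which any $p$ members include $q$ with a common point. We show that the largest piercing number of such a family is $\Theta(p(\log p)^{d-2})$. The case $q=2$ determines, in every dimension $d\ge 3$, the order of magnitude in the piercing problem of Gy\'arf\'as and Lehel. It improves the lower bound of Tomon by a factor of $(\log\log p)^{d-2}$, and it also improves the upper bound of Rao, Eom and Kim. As a consequence, $n$ boxes in $\R^d$ always include $\Omega(\sqrt{n/(\log n)^{d-2}})$ that are pairwise intersecting or pairwise disjoint, and this is best possible.
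\end{abstract}

\maketitle

\section{Introduction}

A {\em box} in $\R^d$ is a product of $d$ closed bounded intervals, and a {\em rectangle} is a box in $\R^2$. All families of boxes in this paper are finite. Pairwise intersecting boxes have a common point, so the parameters below depend only on the intersection graph.

Let $H$ be a family of boxes. A {\em matching} in $H$ is a subfamily of pairwise disjoint boxes, and a {\em cover} is a set of points meeting every box. We write $\nu(H)$ for the size of a largest matching and $\tau(H)$ for the size of a smallest cover, also called the {\em piercing number}. Their fractional versions satisfy $\nu\le\nu^*=\tau^*\le\tau$. The {\em degree} of a point is the number of boxes containing it. If all degrees are at most $\Delta$, then $\tau^*(H)\ge |H|/\Delta$.

For $d=1$ Gallai showed that $\tau=\nu$. Wegner \cite{wegner} conjectured in 1965 that rectangles satisfy $\tau\le 2\nu-1$, which was recently disproved \cite{AGRR,bal}. Gy\'arf\'as and Lehel \cite{GL} asked in 1985 how fast $\tau$ can grow with $\nu$ for boxes in $\R^d$. K\'arolyi \cite{karolyi} proved $\tau=O(\nu(\log\nu)^{d-1})$; see also \cite{FK}. Correa, Feuilloley, P\'erez-Lantero and Soto \cite{CFPS} replaced one of the logarithms by $(\log\log\nu)^2$, and the best upper bound in the literature, due to Rao, Eom and Kim \cite{REK}, is
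$$\tau=O\big(\nu(\log\nu)^{d-2}\log\log\nu\,\log\log\log\nu\big).$$
The best lower bound is due to Tomon \cite{tomon}, who constructed families with
$$\tau=\Omega\Big(\nu\Big(\frac{\log\nu}{\log\log\nu}\Big)^{d-2}\Big).$$

A family has the {\em $(p,q)$ property} if any $p$ of its members include $q$ with a common point. Thus the $(p,2)$ property says that $\nu<p$. Zerbib \cite{zerbib}, extending a method of Alon \cite{alon}, bounded the piercing number of unions of intervals and of subtrees under the $(p,q)$ property. Her method is to bound $\tau^*$ first, by charging each intersection to its extreme points, and only then to round to an integral cover.

In this paper we carry this method over to boxes, and we construct families showing that the resulting bound is sharp for every $d\ge3$. Implied constants may depend on $d$ and $q$, and we have not tried to optimize them.

\begin{theorem}\label{main}
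Fix integers $d\ge 3$ and $q\ge 2$. As $p\to\infty$, the maximum of $\tau(H)$ over all families $H$ of boxes in $\R^d$ with the $(p,q)$ property is
$$\Theta\big(p(\log p)^{d-2}\big).$$
The same holds for $\tau^*(H)$.
\end{theorem}

The main new ingredient is the following construction. A {\em dyadic box} is a product of intervals of the form $[a2^{-j},(a+1)2^{-j})$ with integers $a,j\ge0$. If all sides have length at least $2^{-k}$, then moving every right endpoint to the left by $2^{-k-1}$ gives closed boxes with the same intersection graph. So we may treat dyadic boxes as boxes.

\begin{theorem}\label{lower}
For every $d\ge 3$ there is $c>0$ with the following property. For every sufficiently large power $k$ of $d$, there is a non-empty family $H$ of dyadic boxes of volume $2^{-k}$ in $[0,1)^d$ such that all degrees are at most $dk+1$ and
$$|H|\ge c\,k^{d-1}\nu(H).$$
\end{theorem}

As in \cite{tomon}, we start from grid boxes of equal volume and many different shapes, and we keep a sparse random subfamily. If boxes are kept independently, then kept boxes of similar shapes rarely meet. The shapes must then be spaced far apart, which costs a power of $\log\log\nu$. We instead let similar shapes share most of their random choices, in a nested way. We bound $\nu$ by an orthogonality argument in the spirit of Lov\'asz \cite{lovasz}, which loses only a constant factor over all the scales together.

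In the other direction we prove:

\begin{theorem}\label{upper}
Every non-empty family $H$ of boxes in $\R^d$, $d\ge 2$, satisfies
$$\tau(H)\le 2^{15}\,\nu(H)\big(1+\log_2\nu(H)\big)^{d-2}.$$
\end{theorem}

Together the two bounds also settle the Ramsey problem for boxes. Here Tomon \cite{tomon} had the upper bound $O\big(\sqrt{n}\,(\log n/\log\log n)^{-(d-2)/2}\big)$.

\begin{theorem}\label{ramsey}
Fix $d\ge3$. The largest $s$ such that every family of $n$ boxes in $\R^d$ has $s$ pairwise intersecting or $s$ pairwise disjoint members is $\Theta\big(\sqrt{n/(\log n)^{d-2}}\big)$.
\end{theorem}

Section \ref{sec:simplices} contains a lemma on nested simplices, which is used in Section \ref{sec:dyadic} to prove Theorem \ref{lower}. In Section \ref{sec:rect} we bound $\tau^*$ for rectangles. Theorems \ref{upper} and \ref{main} are proved in Section \ref{sec:boxes}, and Theorem \ref{ramsey} in Section \ref{sec:ramsey}.

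For the upper bound we follow the two steps of \cite{alon,zerbib}, and we quote one result for each step. The first says that First-Fit colors an interval graph of clique number $\omega$ with at most $8\omega$ colors. A linear bound was first proved by Kierstead \cite{kierstead}. We use it in the following form.

\begin{theorem}[\cite{PRV,NB}]\label{ff}
Let $\mathcal K_1,\dots,\mathcal K_T$ be non-empty finite families of closed intervals, each consisting of pairwise disjoint intervals. Suppose that for all $i<j$, every interval of $\mathcal K_j$ meets an interval of $\mathcal K_i$. Then some point is covered by at least $T/8$ of the families.
\end{theorem}

The second result rounds fractional covers in the plane.

\begin{theorem}[Rao, Eom and Kim, \cite{REK}]\label{round}
Let $g\ge 1$, and let $H$ be a family of rectangles such that $\tau^*(H')\le g\,\nu(H')$ for all $H'\subseteq H$. Then
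$$\tau(H)\le 2\tau^*(H)\big(1+8\ln(12e\cdot 24^{1/4}g)\big).$$
\end{theorem}

\section{A lemma on nested simplices}\label{sec:simplices}

The shape of a dyadic box of volume $2^{-k}$ is described by a vector $t\in\Z_{\ge0}^d$ with coordinate sum $k$. In this section we arrange a positive proportion of these vectors as the leaves of a rooted tree. For a leaf $L$, we denote by $\pth(L)$ the set of nodes on the path from the root to $L$, including $L$ and excluding the root.

\begin{lemma}\label{tree}
For every $d\ge3$ there is $C$ such that for every sufficiently large power $k$ of $d$ there is a finite rooted tree with the following data. Every non-root node $U$ has a vector $m(U)\in\Z_{\ge0}^d$ and an integer $r(U)\ge1$. Every leaf $L$ has a vector $t(L)\in\Z_{\ge0}^d$ with coordinate sum $k$. Writing $\delta_U=2^{-r(U)}$, the following hold for all non-root nodes $U,V$ and all leaves $L$.
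\begin{itemize}
\item[(i)] There are at least $k^{d-1}/C$ leaves.
\item[(ii)] If $U$ is a proper descendant of $V$, then $m_i(U)\ge m_i(V)+3r(V)$ for all $i$. If $V\in\pth(L)$, then $t_i(L)\ge m_i(V)+3r(V)$ for all $i$.
\item[(iii)] If $V\notin\pth(L)$, then $t_i(L)\le m_i(V)$ for some $i$.
\item[(iv)] The sum of $\delta_U$ over the children of any node is at most $1/2$, and the sum of $\delta_U$ over $\pth(L)$ is at most $1$.
\item[(v)] There is $\pi>0$, independent of $L$, with $\pi\le\prod_{U\in\pth(L)}\delta_U\le C\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $k=d^h$ and $\Lambda=\{t\in\R^d:\sum_i t_i=k\}$. We measure subsets of $\Lambda$ by the volume of their projection to the first $d-1$ coordinates, and we ignore sets of measure zero. For $0\le j\le h$, a {\em cell of level $j$} is a non-empty set of the form
$$\Lambda\cap\prod_{i=1}^d\,(m_i,\,m_i+d^j),\qquad m\in d^j\Z^d.$$
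We call $m$ its {\em corner}. Any two cells are nested or disjoint, and for $j\ge 1$ a cell of level $j$ is a union of cells of level $j-1$.

The corner of a cell of level $j$ satisfies $k-\sum_i m_i=\kappa d^j$ for an integer $1\le\kappa\le d-1$. If $\kappa=1$ we call the cell a {\em simplex}. It then equals $\{t\in\Lambda: t_i>m_i\text{ for all }i\}$, and its volume is $d^{j(d-1)}/(d-1)!$.

Every cell of level $j\ge1$ contains a simplex of level $j-1$. Indeed, since $\kappa d-1\le d(d-1)$, there is $s\in\{0,\dots,d-1\}^d$ with coordinate sum $\kappa d-1$, and we may take the corner $m+d^{j-1}s$. A cell of level $j$ has volume at most $d^{j(d-1)}$, so this simplex occupies at least a fraction $\theta=1/(d^{d-1}(d-1)!)$ of it.

Put $j^-=\lceil j/2\rceil$, $j^+=\lfloor 3j/4\rfloor$ and $\eta_j=d^{2-j/4}+(1-\theta)^{j/4-2}$. Fix $j_0\ge 8$, depending only on $d$, such that
\begin{equation}\label{j0}
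\sum_{j\ge j_0}\eta_j\le\frac12\qquad\text{and}\qquad 3d^2j\le d^{j^+}\ \text{ for all } j\ge j_0/2,
\end{equation}
and assume $h\ge j_0$.

The nodes of the tree are simplices, and $m(U)$ is the corner of $U$. The root is the simplex of level $h$ with corner $0$. A node of level less than $j_0$ is a leaf. If $U$ is a node of level $j\ge j_0$, let
$$U^\circ=\{t\in\Lambda: t_i>m_i(U)+d^{j^+}\text{ for all } i\}.$$
The children of $U$ are the inclusion-maximal members of the set of simplices that lie in $U^\circ$ and have level in $[j^-,j^+]$. They are pairwise disjoint. For a child $U'$ of level $j'$ we put $r(U')=d^2(j-j')$. For a leaf $L$ of level $j$, let $t(L)$ be any integer point of $\Lambda$ with $t_i(L)\ge m_i(L)+d^{j^+}$ for all $i$. Such a point exists because $j^+\le j-1$, and it lies in $L$.

(i) Let $U$ be a node of level $j\ge j_0$. The set $U^\circ$ is a union of cells of level $j^+$, and
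$$\frac{\vol U^\circ}{\vol U}=\big(1-d^{1+j^+-j}\big)^{d-1}\ge 1-d^{2-j/4}.$$
Select the children level by level, from $j^+$ down to $j^-$. After each level the uncovered part of $U^\circ$ is a union of cells of that level, so the next level covers at least a fraction $\theta$ of it. Since $j^+-j^-\ge j/4-2$, the children miss at most a fraction $\eta_j$ of $U$. Distinct nodes of the same level are disjoint, so by \eqref{j0} the leaves cover at least half of the root. Hence there are at least $\frac12(k/d^{j_0})^{d-1}$ leaves.

(ii) Let $V$ be a non-root node of level $j$. The level of its parent lies in $[j_0,2j]$, so $j\ge j_0/2$ and $3r(V)\le 3d^2j\le d^{j^+}$. All proper descendants of $V$ lie in $V^\circ$. Together with the choice of $t(L)$, this gives (ii).

(iii) If $V\notin\pth(L)$, then $V$ and $L$ are disjoint, and so $t(L)\notin V$.

(iv) Let $U'$ be a child of $U$, and let $j'$ and $j$ be their levels. Since $2^{d^2}\ge 2d^{d-1}$, we have
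$$\delta_{U'}\le\tfrac12\,d^{-(d-1)(j-j')}=\frac{\vol U'}{2\vol U},$$
which gives the first claim. Also $j-j'\ge j/4$, so $\delta_{U'}\le 2^{-j}$. The levels along a path are distinct positive integers, which gives the second claim.

(v) If $L$ has level $j$, then the product equals $2^{-d^2(h-j)}$, and $0\le j<j_0$. Take $\pi=2^{-d^2h}$.
\end{proof}

\section{Sparse families of dyadic boxes}\label{sec:dyadic}

Fix $d$, $k$ and a tree as in Lemma \ref{tree}. Let $G=(\F_2^k)^d$, with the uniform probability measure $\mu$. We read $x=(x_1,\dots,x_d)\in G$ as the first $k$ binary digits of the coordinates of a point in $[0,1)^d$. A {\em box of type $t$} is obtained by prescribing the first $t_i$ digits of $x_i$ for every $i$. If $\sum_i t_i=k$, then these are dyadic boxes of volume $2^{-k}$, and there are $2^k$ of them. A function on $G$ {\em has type $t$} if it is constant on every box of type $t$.

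We first need a set of prescribed density with small Fourier coefficients.

\begin{lemma}\label{bias}
Let $r\ge1$ and $\delta=2^{-r}$. There is a set $A_r\subset\F_2^{3r}$ of density $\delta$ such that $|\E\,\one_{A_r}\chi|\le\delta^2$ for every non-trivial character $\chi$.
\end{lemma}

\begin{proof}
Identify $\F_2^{3r}$ linearly with $F^3$, where $F$ is the field with $2^r$ elements, and let $A_r=\{(u,v,uv):u,v\in F\}$. The Fourier coefficients are
$$\delta^3\sum_{u,v\in F}(-1)^{\operatorname{Tr}(\alpha u+\beta v+\gamma uv)},\qquad \alpha,\beta,\gamma\in F.$$
If $\gamma=0$ and $(\alpha,\beta)\ne(0,0)$, the sum vanishes. If $\gamma\neq0$, the sum over $v$ vanishes for all but one value of $u$, so the coefficient has absolute value $\delta^2$.
\end{proof}

For a non-root node $U$, the {\em $i$-th window of $U$} consists of the digits in positions $m_i(U)+1,\dots,m_i(U)+3r(U)$ of the $i$-th coordinate. For $x\in G$, let $x_i^U\in\F_2^{3r(U)}$ be the restriction of $x$ to this window. Given a shift $a_U\in\F_2^{3r(U)}$, put
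$$S_U=\{x\in G:\ x_1^U+\dots+x_d^U\in A_{r(U)}+a_U\}.$$
Then $\mu(S_U)=\delta_U$. For each leaf $L$ put $S(L)=\bigcap_{U\in\pth(L)}S_U$. By Lemma \ref{tree}(ii), this set is a union of boxes of type $t(L)$. We let $H$ consist of all these boxes, over all leaves $L$.

By (ii) and (iii), different leaves have different types. By (ii), the windows of different nodes in $\pth(L)$ are disjoint, so $\mu(S(L))=\prod_{U\in\pth(L)}\delta_U$. Therefore (i) and (v) give, for every choice of the shifts,
\begin{equation}\label{size}
|H|\ge \frac{k^{d-1}}{C}\,\pi 2^k.
\end{equation}

\begin{lemma}\label{degree}
The shifts can be chosen so that all degrees in $H$ are at most $dk+1$.
\end{lemma}

\begin{proof}
Choose the shifts independently and uniformly, and fix $x\in G$. The events $x\in S_U$ are independent and have probabilities $\delta_U$. For a leaf $U$ let $N_U=\one_{S_U}(x)$, and for any other non-root node let $N_U=\one_{S_U}(x)\sum_{U'}N_{U'}$, where $U'$ runs over the children of $U$. The degree $N$ of $x$ is the sum of $N_U$ over the children of the root.

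We claim that $\E\,2^{N_U}\le1+\delta_U$. For a leaf this is an equality. If it holds for the children $U'$ of some node, then independence and Lemma \ref{tree}(iv) give
$$\E\,2^{\sum_{U'}N_{U'}}\le\prod_{U'}(1+\delta_{U'})\le e^{1/2}<2.$$
If this node is a non-root node $U$, it follows that $\E\,2^{N_U}\le(1-\delta_U)+2\delta_U$, which proves the claim. If it is the root, we get $\E\,2^N<2$. Hence $N\ge dk+2$ with probability less than $2^{-dk-1}$. As $|G|=2^{dk}$, the lemma follows from the union bound.
\end{proof}

We now bound the matching number. We work in $L^2(G,\mu)$, with the orthonormal basis of characters $\chi_\xi(x)=(-1)^{\xi\cdot x}$, $\xi\in G$. For a non-root node $U$, let $P_U$ be the orthogonal projection onto the span of
$$\{\chi_\xi:\ \xi_i^U=0\text{ for at least one }i\}.$$
All these projections are diagonal in the same basis, so they commute with one another. They also preserve the mean of a function.

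\begin{lemma}\label{proj}
Let $U$ be a non-root node.
\begin{itemize}
\item[(a)] If $\varphi$ vanishes outside $S_U$, then $\|P_U\varphi\|^2\le\delta_U(1+d\delta_U)\|\varphi\|^2$.
\item[(b)] If $V$ is a non-root proper ancestor of $U$ and $\varphi$ vanishes outside $S_V$, then so does $P_U\varphi$.
\item[(c)] If $L$ is a leaf with $U\notin\pth(L)$ and $\varphi$ has type $t(L)$, then $P_U\varphi=\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\eta\in\F_2^{3r(U)}$, let $\tilde\eta\in G$ be equal to $\eta$ on each of the $d$ windows of $U$ and to $0$ elsewhere. By Lemma \ref{bias},
$$\one_{S_U}=\sum_\eta c_\eta\chi_{\tilde\eta},\qquad c_0=\delta_U,\qquad |c_\eta|\le\delta_U^2\ \text{ for }\eta\ne0.$$

(a) Consider the symmetric operator $\psi\mapsto P_U(\one_{S_U}\psi)$ on the range of $P_U$, written in the basis of characters. The row of $\xi$ has the entry $c_\eta$ in column $\xi+\tilde\eta$, provided that $\xi+\tilde\eta$ vanishes on some window of $U$, and has no other non-zero entries. This condition forces $\eta\in\{\xi_1^U,\dots,\xi_d^U\}$. Thus the absolute values in each row sum to at most $\lambda=\delta_U+d\delta_U^2$, and the operator has norm at most $\lambda$. In particular, $\psi=P_U\varphi$ satisfies $\|\one_{S_U}\psi\|^2\le\lambda\|\psi\|^2$. Therefore
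$$\|\psi\|^2=\langle\varphi,\psi\rangle=\langle\varphi,\one_{S_U}\psi\rangle\le\sqrt\lambda\,\|\varphi\|\,\|\psi\|.$$

(b) By Lemma \ref{tree}(ii), every character occurring in $\one_{S_V}$ is indexed by a vector that vanishes on all windows of $U$. Hence multiplication by $\one_{S_V}$ commutes with $P_U$.

(c) By Lemma \ref{tree}(iii), there is $i$ such that $\varphi$ does not depend on the $i$-th window of $U$. So $\xi_i^U=0$ for every character $\chi_\xi$ occurring in $\varphi$.
\end{proof}

\begin{lemma}\label{matching}
For every choice of the shifts, $\nu(H)\le e^dC\pi2^k$.
\end{lemma}

\begin{proof}
Let $M$ be a non-empty matching in $H$. For a leaf $L$, let $g_L$ be the indicator function of the union of the boxes of type $t(L)$ in $M$. For any other node $U$, including the root, define
$$g_U=\sum_{U'\text{ child of }U}P_{U'}g_{U'}.$$
Write $g$ for the function at the root, and put $\sigma=2^{-k}|M|$. Then
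$$\E\,g=\sum_L\E\,g_L=\sum_L\|g_L\|^2=\sigma.$$

We claim that $P_{U'}g_{U'}$ and $P_{U''}g_{U''}$ are orthogonal for any two children $U'\ne U''$ of the same node. The first function is a sum of terms $\Pi'g_{L'}$, where $L'$ is a leaf in the subtree of $U'$ and $\Pi'$ is the product of the projections along the path from $U'$ to $L'$. The second is a sum of similar terms $\Pi''g_{L''}$. By Lemma \ref{proj}(c) we have $\Pi'g_{L''}=g_{L''}$ and $\Pi''g_{L'}=g_{L'}$. Since the projections are symmetric and commute,
$$\langle\Pi'g_{L'},\Pi''g_{L''}\rangle=\langle\Pi''g_{L'},\Pi'g_{L''}\rangle=\langle g_{L'},g_{L''}\rangle.$$
The last product is $0$ because $M$ is a matching. This proves the claim.

Next, $g_L$ vanishes outside $S_V$ for all $V\in\pth(L)$. By Lemma \ref{proj}(b) and induction from the leaves, $g_U$ vanishes outside $S_V$ whenever $V$ is $U$ or an ancestor of $U$, other than the root. So Lemma \ref{proj}(a) applies at every non-root node, and with the claim it gives
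$$\|g_U\|^2\le\sum_{U'\text{ child of }U}\delta_{U'}(1+d\delta_{U'})\,\|g_{U'}\|^2$$
for every node $U$ that is not a leaf. Iterating, and using Lemma \ref{tree}(iv) and (v), we obtain
$$\sigma^2\le\|g\|^2\le\sum_L\|g_L\|^2\prod_{U\in\pth(L)}\delta_U(1+d\delta_U)\le e^dC\pi\,\sigma.$$
Hence $|M|=2^k\sigma\le e^dC\pi2^k$.
\end{proof}

\noindent{\em Proof of Theorem \ref{lower}.}
Choose the shifts by Lemma \ref{degree}. By \eqref{size} and Lemma \ref{matching}, we have $|H|\ge e^{-d}C^{-2}k^{d-1}\nu(H)$.
\qed

\section{Fractional covers in families of rectangles}\label{sec:rect}

In this section we prove the fractional estimate that is needed for Theorem \ref{upper}.

\begin{theorem}\label{frac}
Every family $H$ of rectangles satisfies $\tau^*(H)\le128\,\nu(H)$.
\end{theorem}

After enlarging the rectangles slightly, we may assume that they have non-empty interiors and that no two sides are collinear. We write $R=X(R)\times Y(R)$. Define a partial order on $H$ by
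$$Q\succeq R\quad\text{if}\quad X(Q)\supseteq X(R)\ \text{ and }\ Y(Q)\subseteq Y(R).$$
For a weight function $w\ge0$ on a subfamily of $H$, let $|w|$ be the total weight, and let $\rho_w(z)=\sum_{R\ni z}w(R)$ be the {\em load} at the point $z$.

The first lemma is a planar form of the endpoint count in \cite[Lemma 3.1]{zerbib}. Counting corners in an antichain goes back to Asplund and Gr\"unbaum \cite{AG}.

\begin{lemma}\label{corners}
If $w$ is a weight function on an antichain of $H$ and $\rho_w\le2$ everywhere, then $|w|\le8\nu(H)$.
\end{lemma}

\begin{proof}
Let $Q$ and $R$ be incomparable and intersecting. Each side of $Q\cap R$ lies on a side of $Q$ or of $R$. We claim that at least two corners of $Q\cap R$ are corners of $Q$ or of $R$. If the two vertical sides come from different rectangles, then each horizontal side contains such a corner. Suppose that both come from, say, $Q$. Since $R\not\succeq Q$, some horizontal side also comes from $Q$, and its endpoints are corners of $Q$.

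We may assume that $w$ is positive. Let $N(R)$ be the total weight of the rectangles meeting $R$, including $R$. By the claim,
$$\sum_Rw(R)N(R)\le\sum_Rw(R)\sum_{z\text{ corner of }R}\rho_w(z)\le8|w|.$$
So $N(R)\le8$ for some $R$. Select $R$, delete all rectangles meeting it, and repeat. This produces a matching of size at least $|w|/8$.
\end{proof}

In the second lemma we bound the load by looking at an extreme witness, as in \cite[Lemma 5.1]{zerbib}.

\begin{lemma}\label{fixed}
For every non-empty $\mathcal A\subseteq H$ there is $w:\mathcal A\to[0,1]$ such that $\rho_w\le2$ everywhere, and for every $R\in\mathcal A$ and $x\in X(R)$ there is $y\in Y(R)$ with $\rho_w(x,y)\ge1$.
\end{lemma}

\begin{proof}
For $w\in[0,1]^{\mathcal A}$ and $R\in\mathcal A$ let
$$c_w(R)=\min_{x\in X(R)}\ \max_{y\in Y(R)}\rho_w(x,y).$$
Only finitely many linear functions of $w$ occur here, so $c_w(R)$ is continuous in $w$. Also $c_w(R)\ge w(R)$. By Brouwer's theorem there is $w$ such that for all $R\in\mathcal A$,
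$$w(R)=\min\big\{1,\max\{0,\,w(R)+1-c_w(R)\}\big\}.$$
If $c_w(R)<1$, then $w(R)<1$ and the right side exceeds $w(R)$. Hence $c_w(R)\ge1$ for all $R$, which is the second assertion. Similarly, $w(R)>0$ implies $c_w(R)\le1$. So every $R$ of positive weight has a witness $x_R\in X(R)$ such that $\rho_w\le1$ on $\{x_R\}\times Y(R)$.

Fix a point $(a,b)$. Consider the rectangles of positive weight that contain it and have $x_R\ge a$, and let $Q$ be one of them with the smallest witness. All of them contain $(x_Q,b)$, and $b\in Y(Q)$. So their total weight is at most $1$. The same holds for those with $x_R<a$. Thus $\rho_w(a,b)\le2$.
\end{proof}

We now split a fractional matching into pieces given by Lemma \ref{fixed}, and we bound the number of pieces on a single vertical line. On-line coloring of intervals, in a different form, also underlies the rectangle coloring of Chalermsook and Walczak \cite{CW}.

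\medskip
\noindent{\em Proof of Theorem \ref{frac}.}
Let $f$ be a maximum fractional matching, so that $\rho_f\le1$ and $|f|=\tau^*(H)$. Let $n=|H|$, and let $M$ be a positive integer. For $j=1,2,\dots$ define
$$H_j=\Big\{R\in H:\ \sum_{i<j}w_i(R)<Mf(R)\Big\}.$$
If $H_j$ is empty we stop. Otherwise, let $w_j$ be given by Lemma \ref{fixed} for the antichain of maximal elements of $H_j$, extended by $0$ to $H$. Note that $H_1\supseteq H_2\supseteq\cdots$. Every $R$ receives total weight at most $Mf(R)+1$, so
\begin{equation}\label{load}
\sum_j\rho_{w_j}(z)\le M+n\qquad\text{for every point }z.
\end{equation}
Every $R\in H_j$ satisfies $Q\succeq R$ for some maximal $Q\in H_j$. It follows that
\begin{equation}\label{hit}
\max_{y\in Y(R)}\rho_{w_j}(x,y)\ge1\qquad\text{for all }R\in H_j\text{ and }x\in X(R).
\end{equation}

Suppose that $H_T\neq\emptyset$. We show that $T\le16(M+n)$. Fix $x\in X(R_0)$ for some $R_0\in H_T$. For $j\le T$, the set $\{y:\rho_{w_j}(x,y)\ge1/2\}$ is a finite union of closed intervals. Let $\mathcal K_j$ be the family of those components of this set that contain $Y(Q)$ for some $Q\in H_j$ with $x\in X(Q)$.

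Every $y$ with $\rho_{w_j}(x,y)\ge1$ lies in a member of $\mathcal K_j$. Indeed, let $[\alpha,\beta]$ be the component containing $y$. The rectangles through $(x,y)$ that reach below $\alpha$ all contain a point $(x,\alpha-\varepsilon)$ of load less than $1/2$, so their total $w_j$-weight is less than $1/2$. The same holds for those that reach above $\beta$. Hence some rectangle $Q$ through $(x,y)$ has $w_j(Q)>0$ and $Y(Q)\subseteq[\alpha,\beta]$.

By \eqref{hit} applied to $R_0$, the families $\mathcal K_1,\dots,\mathcal K_T$ are therefore non-empty. If $i<j$ and $K\in\mathcal K_j$, then $K\supseteq Y(Q)$ for some $Q\in H_j\subseteq H_i$ with $x\in X(Q)$. By \eqref{hit} again, $K$ meets a member of $\mathcal K_i$. Theorem \ref{ff} now gives a point $y$ with $\rho_{w_j}(x,y)\ge1/2$ for at least $T/8$ values of $j$, and \eqref{load} yields $T\le16(M+n)$.

So the process stops after at most $16(M+n)$ steps, and then $\sum_jw_j\ge Mf$. By Lemma \ref{corners},
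$$M\tau^*(H)\le\sum_j|w_j|\le128(M+n)\,\nu(H).$$
Letting $M\to\infty$ completes the proof.
\qed

\section{The $(p,q)$ property in families of boxes}\label{sec:boxes}

\noindent{\em Proof of Theorem \ref{upper}.}
For $d=2$, Theorems \ref{frac} and \ref{round} with $g=128$ give $\tau\le150\,\tau^*\le2^{15}\nu$.

For $d\ge3$ we use the halving argument of \cite{karolyi,FK}, with induction on $d$ and on $\nu=\nu(H)$. Let $a$ be the least number such that the boxes contained in $\{x_d\le a\}$ have matching number greater than $\nu/2$. Then the boxes contained in $\{x_d<a\}$ have matching number at most $\nu/2$, and so do the boxes contained in $\{x_d>a\}$. The remaining boxes meet the hyperplane $x_d=a$, and their sections form a family of boxes in $\R^{d-1}$ with matching number at most $\nu$. Writing $\ell=\log_2\nu$, we get
$$\tau(H)\le2^{15}\Big(2\cdot\frac\nu2\,\ell^{d-2}+\nu(1+\ell)^{d-3}\Big)\le2^{15}\nu(1+\ell)^{d-2}.\qquad\qed$$

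To pass from $q=2$ to general $q$ in the lower bound, we use the following observation.

\begin{lemma}\label{pq}
A family $H$ of dyadic boxes has the $(p,q)$ property whenever $p>(q-1)^{2^{d-1}}\nu(H)$.
\end{lemma}

\begin{proof}
For $J\subseteq\{1,\dots,d-1\}$, write $B\le_JB'$ if the $i$-th side of $B$ is contained in that of $B'$ for all $i\in J$, and contains it for all other $i\le d$. These are $2^{d-1}$ partial orders, and the members of a chain have a common point. Intersecting dyadic intervals are nested, so any two intersecting members of $H$ are comparable in one of these orders.

Suppose that no $q$ members of $H'\subseteq H$ have a common point. Label each $B\in H'$ by the list, over all $J$, of the sizes of the longest $\le_J$-chains in $H'$ with top element $B$. There are at most $(q-1)^{2^{d-1}}$ labels, and distinct boxes with the same label are disjoint. Hence $|H'|<p$.
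\end{proof}

\noindent{\em Proof of Theorem \ref{main}.}
The $(p,q)$ property implies $\nu<p$, so the upper bound follows from Theorem \ref{upper}.

For the lower bound, let $N=\lfloor(p-1)/(q-1)^{2^{d-1}}\rfloor$, and let $k$ be the largest power of $d$ with $2^k\le N$. Then $k>(\log_2N)/d$. Let $H_0$ be the family given by Theorem \ref{lower}. Comparing volumes shows that $\nu(H_0)\le2^k\le N$. Let $H$ be the union of $\lfloor N/\nu(H_0)\rfloor$ translates of $H_0$ by distinct vectors of $\Z_{\ge0}^d$. Then $\nu(H)\le N$, so $H$ has the $(p,q)$ property by Lemma \ref{pq}. Finally,
$$\tau(H)\ge\tau^*(H)\ge\frac{|H|}{dk+1}\ge\frac{N}{2\nu(H_0)}\cdot\frac{c\,k^{d-1}\nu(H_0)}{dk+1}=\Omega\big(p(\log p)^{d-2}\big).\qquad\qed$$

\section{Cliques and matchings in families of boxes}\label{sec:ramsey}

\noindent{\em Proof of Theorem \ref{ramsey}.}
Put $s=\sqrt{n/(\log n)^{d-2}}$. Let $H$ be a family of $n$ boxes with maximum degree $\Delta$. By Theorem \ref{upper},
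$$n\le\Delta\,\tau(H)=O\big(\Delta\,\nu(H)(\log n)^{d-2}\big),$$
so $\max\{\Delta,\nu(H)\}=\Omega(s)$.

Conversely, let $n$ be large, let $k$ be the largest power of $d$ with $2^k\le n^{1/4}$, and let $H_0$ be given by Theorem \ref{lower}. Then $\nu(H_0)\le s$ and $dk+1\le s$. For a constant $A$, take $\lceil As/\nu(H_0)\rceil$ disjoint translates of $H_0$, and replace each box by $\lceil s/(dk+1)\rceil$ copies. The copies can be made distinct by enlarging them slightly. The resulting family has matching number at most $(A+1)s$, and all its degrees are at most $2s$. Its size is at least
$$\frac{As^2\,|H_0|}{(dk+1)\,\nu(H_0)}\ge\frac{Ac}{d+1}\,s^2k^{d-2}.$$
Since $k=\Omega(\log n)$, this is at least $n$ when $A$ is large enough in terms of $d$. Any $n$ of these boxes form the required family.
\qed

\end{document}
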